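\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textit{Step #1.}\par\smallskip}

\begin{document}
\begin{center}
\LARGE The sharp Sobolev exponent for crumpling in codimension two
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In this paper, we consider isometric immersions of an $n$-dimensional Euclidean domain, $n\ge3$, into $\R^{n+2}$. Smooth immersions of this kind are ruled and cannot have a small image, whereas those of class $C^1$ can be crumpled arbitrarily. We locate the transition in the scale of the spaces $W^{2,p}$: it occurs at $p=3$ in every dimension. For each $p<3$, every $1$-Lipschitz map is a uniform limit of isometric immersions of class $C^1\cap W^{2,p}$, and the flat torus $\R^n/\Z^n$ admits such an immersion. Both statements fail for $p=3$. The construction rounds off a folded map without stretching it. Faces of codimension two are removed with bounded curvature, and faces of higher codimension by folding again on smaller and smaller scales.

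\smallskip
\textbf{MSC-2020:} 53C42; 53C24; 46E35; 74K20.
\end{abstract}

\tableofcontents

\section{Introduction}
Thin sheets resist stretching far more than bending. They are therefore idealized as isometric immersions, i.e., as maps $u:\Omega\subseteq\R^n\to\R^{n+k}$ with $\nabla u^\top\nabla u=I$. Whether such a sheet fits into a small ball depends on the regularity of $u$. By the theorem of Nash and Kuiper \cite{Nash,Kuiper} it does in class $C^1$. If $k<n$ and $u$ is smooth, the image contains straight segments that prevent confinement \cite{VWKG}, and no closed flat $n$-manifold can be immersed isometrically \cite{Tompkins}. The singularities that confinement produces for general $n$ and $k$ are studied in the physics literature, e.g., in \cite{KW,DVWK}.
\smallskip

Between the two regimes lie the spaces $W^{2,p}$, whose norms measure bending. For $k=1$, rigidity persists for $p\ge2$ \cite{Pakzad,LiuPakzad}. For $k<n$, Jerrard and Pakzad \cite{JP} proved developability if $p\ge\min\{2k,n\}$, and a weak form of it if $p\ge k+1$. This raises the question of whether crumpling is possible for all $p<k+1$. The aim of this paper is to show that the answer is yes for $k=2$ and all $n\ge3$, see Theorem~\ref{T1}.
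\smallskip

We now describe the argument. We start from a piecewise affine isometric map and round off its faces in the order of their codimension $j$. Near a face the map is the product of a flat factor and a cone over $\R^j$. The case $j=1$ is elementary. For $j\ge2$ there are three ingredients.

First, we replace the tip of the cone by a strictly short core (Proposition~\ref{P:core}). At the boundary of the core, the metric defect degenerates at different rates in different directions. We arrange that it is largest in all directions in which the sheet is curved. This keeps the expected cost of removing the defect finite.

Second, for $j=2$ we remove the defect with bounded curvature (Proposition~\ref{P:plane}). Here both normal directions are needed.

Third, for $j\ge3$ we fold the core again, with cells that shrink towards its boundary, and round off the new creases with relative width $\e$ (Proposition~\ref{P:fill}). This leaves new cores around the new vertices, whose total cost is smaller by a factor $C\e^{j-p}$. The main difficulty is to make $C$ independent of the core. We achieve this by a folding procedure that produces only finitely many types of vertices. For $p<3$ the process can then be iterated.
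\smallskip

Finally, we relate our result to earlier work. Quantitative versions of the Nash--Kuiper theorem have mostly been obtained in H\"older spaces. For $n\ge3$ and $k=2$, the results of \cite{Inauen,LewickaLi} give $C^{1,\alpha}$ with $\alpha<1/(2n-1)$, and thus no control of second derivatives. Surfaces in $\R^4$ are much more flexible: see \cite{Lewicka} for $C^{1,\alpha}$ with $\alpha<1$, and \cite{OpenAI,Guimaraes} for smooth immersions. Our Lemma~\ref{L:correct} is close in spirit to the high-order oscillatory expansions of these papers, and it uses an iteration that goes back to K\"all\'en \cite{Kallen}. The strategy of folding first and rounding afterwards is that of Conti and Maggi \cite{CM} for sheets in $\R^3$. Their rounded maps are not exactly isometric; see \cite{Sharp} for recent work on the energy of confined sheets. We also use Nash's spirals \cite{Nash} and Brehm's extension theorem \cite{Brehm}. The obstruction at $p=3$ is essentially contained in \cite{JP}, and we include a short derivation for completeness.

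\paragraph{Structure of the paper.}
Section~\ref{S:setup} contains the main theorem, a reformulation of the isometry constraint, and the results on cones. The proofs are collected in Section~\ref{S:proofs}.

\paragraph{Notation.}
\begin{itemize}
\item $B_s(x)$ is a Euclidean ball and $B_s=B_s(0)$. Matrices and bilinear forms carry the operator norm.
\item For $h,v$ with values in $\R^2$ we write $h\cdot\nabla^2v=h_1\nabla^2v_1+h_2\nabla^2v_2$. Also $d\phi^2=d\phi\otimes d\phi$.
\item $C$ and $c$ denote large and small positive constants, whose values may vary.
\end{itemize}

\section{Setup and statement of main results}\label{S:setup}
\subsection{Flexibility and rigidity}

\begin{theorem}[Flexibility for $p<3$]\label{T1}
Let $n\ge3$ and $1\le p<3$.
\begin{enumerate}[(a)]
\item (Approximation). Let $\Omega\subseteq\R^n$ be open and bounded. Every $1$-Lipschitz map $\Omega\to\R^{n+2}$ is a uniform limit of isometric immersions in $C^1(\overline\Omega;\R^{n+2})\cap W^{2,p}(\Omega;\R^{n+2})$.
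\item (Tori). The torus $\R^n/\Z^n$ has an isometric immersion into $\R^{n+2}$ of class $C^1\cap W^{2,p}$.
\end{enumerate}
\end{theorem}
(See Section~\ref{S:main} for the proof.)

\begin{proposition}[Rigidity for $p=3$, cf.~\cite{JP}]\label{P:rigid}
Let $n\ge3$. Every isometric immersion $u\in W^{2,3}(B_R;\R^{n+2})$ of the ball $B_R\subseteq\R^n$ has an image of diameter at least $R$. Hence both parts of Theorem~\ref{T1} fail for $p\ge3$.
\end{proposition}
(See Section~\ref{S:main} for the proof.)

\begin{remark}
Theorem~\ref{T1} makes no claim about injectivity. We also do not decide the range $3\le p<k+1$ in codimension $3\le k<n$.
\end{remark}

\subsection{Sections and subsolutions}
For $d\ge1$ we equip $E=\R^d\times\R^2\times\R^d$, with points $z=(x,v,w)$, with the forms
\[
\la z,z'\ra=x\cdot w'+x'\cdot w-v\cdot v',\qquad q(z)=\la z,z\ra .
\]
The substitution
\begin{equation}\label{eq:cayley}
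y=x+\tfrac12w,\qquad u=(x-\tfrac12w,\,v),
\end{equation}
which is familiar from the theory of monotone operators \cite{Minty}, gives $q=|y|^2-|u|^2$. Directions $(0,0,w)\ne0$ are called \emph{vertical}. A plane or simplex is \emph{null} if $q$ vanishes on its directions.

A \emph{section} is a map $z(x)=(x,v(x),w(x))$ on an open subset of $\R^d$, which we identify with its image. For linear maps $P,P':\R^d\to E$ let $\la P,P'\ra$ be the bilinear form $(\xi,\eta)\mapsto\la P\xi,P'\eta\ra$. The \emph{defect} of a section is
\[
D=D[z]=\la\nabla z,\nabla z\ra=2\sym\nabla w-\nabla v^\top\nabla v ,
\]
and $z$ is a \emph{solution} if $D=0$. For a Lipschitz solution on a convex set we have $\sym\nabla w\ge0$. Hence $x\mapsto y$ is bi-Lipschitz, and $y\mapsto u$ is isometric.

A \emph{gauge} is a composition of translations of $E$ with the scalings and shears
\[
(x,v,w)\mapsto(Ax,\,rv,\,r^2A^{-\top}w),\qquad
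(x,v,w)\mapsto\big(x,\,v+Bx,\,w+B^\top v+\tfrac12B^\top Bx+Sx\big).
\]
Here $A$ is invertible, $r>0$, $B\in\R^{2\times d}$, and $S$ is skew. A gauge maps sections to sections and multiplies $q(z-z')$ by $r^2$. Homotheties with positive ratio are gauges.

Throughout, $\theta=\theta(d)>0$ is a sufficiently small constant.

\begin{definition}[Subsolutions and cells]
A \emph{subsolution} is a $C^1$ section whose defect is, at each point, either zero or positive definite. Its \emph{slack set} $U_z=\{D>0\}$ is required to be bounded. For $x\in U_z$ let $|\xi|_x^2=D(x)(\xi,\xi)$. A subset of $U_z$ is a \emph{cell} if any two of its points $x,x'$ satisfy, for all $\xi,\eta\in\R^d$,
\begin{equation}\label{eq:cell}
|(\nabla v(x')-\nabla v(x))\xi|\le\theta|\xi|_x,\qquad
|\la\nabla z(x)\xi,(\nabla z(x')-\nabla z(x))\eta\ra|\le\theta|\xi|_x|\eta|_x .
\end{equation}
Let $r_z(x)$ be the largest $s$ such that $\{x':|x'-x|_x<s\}$ is a cell. On $U_z$ we set
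\[
\rho=|D|^{1/2},\qquad\ell=r_z/\rho,\qquad\kappa=\rho/\ell ,
\]
and outside $U_z$ we set $\rho=\ell=0$.
\end{definition}

One may think of $\rho$, $\ell$ and $\kappa$ as the slope, wavelength and curvature of the wrinkles that will remove the defect. To compare two gradients $P=(I,B,M)$ and $P'=(I,B',M')$ of sections, we use
\[
\Delta(P,P')=|B-B'|+|\la P,P'\ra|^{1/2}+|\la P,P\ra|^{1/2}+|\la P',P'\ra|^{1/2}.
\]

\begin{definition}[Tameness]
For a subsolution $z$ let
\begin{equation}\label{eq:K}
K_z(x)=1+\sup_{0<|x'-x|\le1}\frac{\Delta(\nabla z(x),\nabla z(x'))}{|x'-x|+\ell(x)} .
\end{equation}
On $U_z$ let $\sigma_z=\min\{1,\ell\}$. For $x\notin U_z$ let $\sigma_z(x)$ be the supremum of all $s\in(0,1]$ such that $z$ is a $C^3$ solution on $B_s(x)$ with $|\nabla^2v|+|\nabla^3v|\le1/s$, or zero if there is no such $s$. We call $z$ \emph{$p$-tame} if $K_z\in L^p_{\rm loc}$ and $\sigma_z^{-\alpha}\in L^1_{\rm loc}$ for some $\alpha>0$.
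\end{definition}

Note that $\kappa\le K_z$, and that gauges preserve tameness. A $p$-tame solution belongs to $W^{2,p}_{\rm loc}$, see \eqref{eq:Delta} below.

\subsection{Cones and their resolutions}
A \emph{fold} is a continuous solution that is affine on each piece of a locally finite decomposition into convex polytopes. A \emph{cone} is a fold over $\R^d$ that is invariant under the homotheties about one of its points. Such a point is called a vertex. The vertices form an affine space of dimension $d-j$, and $j$ is the \emph{order} of the cone. The \emph{tangent cone} $f_x$ of a fold $f$ is the cone with vertex $f(x)$ that agrees with $f$ near $x$. The tangent cones of a cone $\Gamma$, other than $\Gamma$ itself, have lower order.

\begin{definition}[Resolutions]
A \emph{resolution} of a cone $\Gamma$ is a subsolution $\widetilde\Gamma$ on $\R^d$ that is invariant under the translations preserving $\Gamma$ and satisfies $\widetilde\Gamma-\Gamma\in W^{1,\infty}$. We require that $\widetilde\Gamma=\Gamma$ in order $0$, and that $\widetilde\Gamma$ is smooth in order $1$. By $\widetilde\Gamma^\e$ we denote its image under the homothety of ratio $\e$ about a vertex.

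Resolutions of a family of cones and of all their tangent cones are \emph{compatible} if the following holds. For each of these cones $\Gamma$, every $x\in\R^d$ has a neighborhood on which $\widetilde\Gamma^\e=(\widetilde{\Gamma_x})^\e$ for all small $\e$.
\end{definition}

\begin{theorem}[Resolution of cones]\label{T2}
Let $1\le p<p_1<3$. Let $\Gamma$ be a cone whose tangent cones of lower order have compatible resolutions by $p_1$-tame solutions. Then $\Gamma$ has a resolution, compatible with these, that is a $p$-tame solution.
\end{theorem}
(See Section~\ref{S:fill} for the proof.)\medskip

The theorem is a consequence of the next three results.

\begin{proposition}[Slack cores]\label{P:core}
In the situation of Theorem~\ref{T2}, let $\Gamma$ have order $d\ge2$. Then $\Gamma$ has a compatible resolution that is a $p$-tame subsolution.
\end{proposition}
(See Section~\ref{S:core} for the proof.)

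\begin{proposition}[The planar case]\label{P:plane}
If $d=2$ in Proposition~\ref{P:core}, then the resolution can be chosen to be a $p$-tame solution of class $C^{1,1}$.
\end{proposition}
(See Section~\ref{S:plane} for the proof.)

\begin{proposition}[Removal of slack]\label{P:fill}
Let $d\ge3$ and $1\le p<3$. Every $p$-tame subsolution on $\R^d$ agrees outside its slack set with a $p$-tame solution on $\R^d$.
\end{proposition}
(See Section~\ref{S:fill} for the proof.)

\section{Proofs}\label{S:proofs}
After some preliminaries, we deduce Theorem~\ref{T1} from Theorem~\ref{T2} in Section~\ref{S:main}. Sections~\ref{S:core} and~\ref{S:plane} treat slack cores and the planar case. In Section~\ref{S:fill} we prove Proposition~\ref{P:fill} and Theorem~\ref{T2} by a joint induction.

\subsection{Auxiliary results for solutions and folds}
Differences of gradients of sections have no $x$-component. Therefore
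\[
\la P-P',P''-P'\ra=-(B-B')^\top(B''-B'),\qquad M'-M=\la P,P'-P\ra+B^\top(B'-B).
\]
With an absolute constant $C_\Delta\ge1$, these identities imply
\begin{equation}\label{eq:Delta}
\begin{aligned}
\Delta(P,P'')&\le C_\Delta\big(\Delta(P,P')+\Delta(P',P'')\big),\\
|P-P'|&\le C\big(1+|B|+\Delta(P,P')\big)\Delta(P,P').
\end{aligned}
\end{equation}
Differentiating $D=0$ gives $\partial_{jk}w_i=\partial_iv\cdot\partial_{jk}v$. With $x_s=x+s(x'-x)$, a $C^3$ solution thus satisfies
\begin{gather}
\la\nabla z(x)\xi,\nabla z(x')\eta\ra=\int_0^1(\nabla v(x_s)-\nabla v(x))\xi\cdot\nabla^2v(x_s)(\eta,x'-x)\,ds,\label{eq:int}\\
\nabla^2v(\xi,\xi)\cdot\nabla^2v(\eta,\eta)=|\nabla^2v(\xi,\eta)|^2.\label{eq:gauss}
\end{gather}
By \eqref{eq:int}, a solution satisfies $K_z\le C/\sigma_z$ locally. If only $v\in C^{1,1}$, then \eqref{eq:int} holds on almost every segment, and $K_z$ is locally bounded.

A subset of $E$ is \emph{monotone} if $q(z-z')\ge0$ for any two of its points. Consider affine coordinates $(y,u)$ in which $q=|y|^2-|u|^2$. A \emph{congruent graph} is the graph, in some such coordinates, of a continuous map $\R^d\to\R^{d+2}$ that is an affine isometry on each piece of a locally finite decomposition into convex polytopes. By \eqref{eq:cayley}, cones are congruent graphs.

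\begin{lemma}[Congruent graphs]\label{L:brehm}\mbox{}
\begin{enumerate}[(a)]
\item (Brehm \cite{Brehm}). Every finite monotone set lies in a congruent graph. If its coordinates $(y,u)$ belong to a subfield of $\R$, the same can be achieved for the corners of all pieces.
\item A congruent graph $\mathcal M$ is monotone and contains every $z$ such that $q(z-z')\ge0$ for all $z'\in\mathcal M$. It contains every null simplex with corners in $\mathcal M$. If no piece contains a vertical direction, then $\mathcal M$ is a fold over an open set.
\item Let $\Pi$ be a null $d$-plane. For almost every $Q\in\operatorname{SO}(d+2)$, acting on the variable $u$ of \eqref{eq:cayley}, the plane $Q\Pi$ contains no vertical direction.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We recall Brehm's construction to justify the statement on fields. Start from the bounded map
\begin{equation}\label{eq:periodic}
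u(y)=\big(\dist(y_1,\Z),\dots,\dist(y_d,\Z),0,0\big)
\end{equation}
and insert the points one at a time. For a new point $(y_0,u_0)$, the set $O=\{|u(y)-u_0|>|y-y_0|\}$ is bounded and contains no earlier point. Unless it is empty, it is star-shaped about $y_0$. On $O$ one replaces the graph by the cone from $(y_0,u_0)$ over the graph of $u|_{\partial O}$. Since $|u-u_0|^2-|y-y_0|^2$ is affine on each piece, the new corners solve linear equations over the field.

(b) The map is $1$-Lipschitz, so $\mathcal M$ is monotone. For the second claim take the point $z'\in\mathcal M$ with the same $y$ as $z$. The third follows because $q(\cdot-z')$ is affine on a null simplex. Two distinct points of $\mathcal M$ with the same $x$ differ by a vertical vector, by monotonicity, and then $\mathcal M$ contains the segment between them. Without vertical directions, the projection to $x$ is therefore injective. It is open by invariance of domain.

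(c) $\Pi$ is parallel to the graph of a linear isometry $F$. The condition says that $\xi\mapsto QF\xi+(\xi,0)$ is injective. It fails on an algebraic subset of the connected group $\operatorname{SO}(d+2)$, and it holds when $QF\xi\equiv(\xi,0)$.
\end{proof}

\begin{lemma}[Gluing]\label{L:glue}
Let $f$ be a fold whose tangent cones have compatible resolutions. Let $V_i$ be finitely many compact sets such that $f=f_{x_i}$ near $V_i$. Then, for small $\e$, the sections $(\widetilde{f_{x_i}})^\e|_{V_i}$ agree on all overlaps.
\end{lemma}
\begin{proof}
At $x\in V_i\cap V_j$, both $f_{x_i}$ and $f_{x_j}$ have the tangent cone $f_x$. Both sections thus equal $(\widetilde{f_x})^\e$ on a fixed neighborhood of $x$ for small $\e$. We conclude by compactness.
\end{proof}

\subsection{The threshold: proof of Theorem~\ref{T1} and Proposition~\ref{P:rigid}}\label{S:main}
\begin{proof}[Proof of Theorem~\ref{T1}]
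(a) Restrict the given map to a finite $\delta$-net of $\Omega$. Lemma~\ref{L:brehm}(a) yields a piecewise isometric map on $\R^n$ that is $2\delta$-close to it on $\Omega$. After a rotation of the target, which we undo at the end, its graph is a fold $f$ by Lemma~\ref{L:brehm}(b),(c).

Consider a compact part of $f$ that corresponds to a large ball around $\overline\Omega$. It has finitely many tangent cones. We apply Theorem~\ref{T2} to them by increasing order, with exponents that decrease to $p$. Lemma~\ref{L:glue} gives solutions $f^\e\in C^1\cap W^{2,p}$ near this compact part, which converge uniformly to $f$. The associated maps $x\mapsto y$ are local diffeomorphisms, are injective on balls, and converge uniformly to a homeomorphism. For small $\e$ they are therefore injective on the compact part, with an image that contains a neighborhood of $\overline\Omega$. Now \eqref{eq:cayley} gives the required immersions.

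(b) We argue in the same way with the periodic map \eqref{eq:periodic}. Its rotated graph is a fold that is invariant under a lattice of translations of $E$, with compact quotient. We resolve one tangent cone in each orbit and translate the result. Then $f^\e$ is invariant, so that $u$ is $\Z^n$-periodic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:rigid}]
By \cite[Proposition~2.1]{JP}, for a $W^{2,2}$ isometric immersion of codimension $k<n$, the derivative of the map $\nabla u$ has rank at most $k$ almost everywhere. Almost every slice $V$ of $B_R$ by a translate of $\R^3$ is a ball on which $u\in W^{2,3}$ and this rank bound holds. Let $y_0$ be its center and $g=|u-u(y_0)|^2-|y-y_0|^2$ on $V$. Then $\nabla^2g=2(u-u(y_0))\cdot\nabla^2u$ has rank at most two. Aleksandrov's estimate
\[
\sup_Vg\le\sup_{\partial V}g+CR\,\|\det\nabla^2g\|_{L^1(V)}^{1/3},
\]
see \cite[Lemma~9.2]{GT}, extends to $W^{2,3}(V)$ by approximation. Since $g(y_0)=0$, we have $g\ge0$ at some point of $\partial V$. Let $y_0\to0$.
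\end{proof}

\subsection{Slack cores: proof of Proposition~\ref{P:core}}\label{S:core}
We place the vertex of $\Gamma$ at the origin.

\step{1 -- A first subsolution}
Cover the unit sphere by the interiors of finitely many closed caps, near each of which $\Gamma$ equals its tangent cone at the center of the cap. The origin is a vertex of these cones. By the argument of Lemma~\ref{L:glue} and scaling, their rescaled resolutions define a $p_1$-tame solution $\Gamma^\e$ on $\{|x|>C\e\}$, with $|\Gamma^\e-\Gamma|\le C\e$ and $|\nabla\Gamma^\e|\le C$. It suffices to find, for one $\e$, a $p$-tame subsolution that equals $\Gamma^\e$ outside $B_2$. Its dilation by $1/\e$ is then a compatible resolution.

Since $\Gamma$ is monotone and $q=0$ on $\Gamma$, we have $\la z,z'\ra\le0$ for $z,z'\in\Gamma$. Let $e$ be the integral of $\Gamma$ over the unit sphere. If $\la e,z_0\ra=0$ for some $z_0\in\Gamma\setminus\{0\}$, then $z_0$ is orthogonal to $\Gamma$. Lemma~\ref{L:brehm}(b) would give $\Gamma+\R z_0=\Gamma$, which is impossible in order $d$. After scaling $e$ we thus have $\la e,\Gamma(x)\ra\le-|x|$.

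Fix $s>0$ with $|\la e,\Gamma\ra|\le\frac14$ on $B_{4s}$, and a cut-off function $\zeta$ that equals $0$ on $B_s$ and $1$ outside $B_{2s}$. With a nonnegative mollifier set $\hat z=\zeta\Gamma^\e+(1-\zeta)\,\Gamma*\varphi_\e$. The defect is a concave function of the gradient, so $D[\hat z]\ge-C\e$. It vanishes outside $B_{2s}$. On $B_3$ define
\[
t=t_0+\la e,\hat z\ra+\tfrac1{10}|x|^2 .
\]
By Fubini's theorem we can choose $t_0\in(\frac9{10},1)$ such that $|t|^{-1/2}\in L^1(B_3)$. For small $\e$ we have $t>\frac12$ on $B_{4s}$ and $t<-\frac12$ on $B_3\setminus B_2$. Let $\tau=\max\{t,0\}$, extended by zero, and $U=\{\tau>0\}$.

Let $K,\sigma$ be the tameness functions of $\Gamma^\e$, both set to $1$ on $B_{s/2}$. By H\"older's inequality there is an integer $b\ge3$, independent of $\e$, such that
\[
\bar K:=K\sigma^{-1/(b-2)}\in L^p(B_3).
\]
Put $a=10b$ and $X=\mu\tau^a\big(e+(0,0,x/5)\big)$. Then
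\begin{equation}\label{eq:X}
2\sym\la\nabla X,\nabla\hat z\ra=2\mu\big(a\tau^{a-1}dt^2+\tfrac15\tau^aI\big),\qquad|\nabla X|\le C\mu\tau^{a-1}.
\end{equation}
We fix first $\mu$ and then $\e$ so small that the form induced by $\hat z+X$ is at least $c(\tau^{a-1}dt^2+\tau^aI)$, and that its $x$-component $\Phi$ is a $C^1$ diffeomorphism. From now on constants may depend on these choices. By \eqref{eq:Delta}, $|\nabla\hat z(x')-\nabla\hat z(x)|\le CK(x)|x'-x|$ on $B_3$.

\step{2 -- Additional slack in the curved directions}
Let $\tau_0$ be small. Choose balls $Q_i$ of bounded overlap, with centers $x_i\in U$ and radii $\tau_i^b$, where $\tau_i=\tau(x_i)\le\tau_0$. Choose them so that there are functions $0\le\chi_i\in C_c^\infty(Q_i)$ with $|\nabla^m\chi_i|\le C_m\tau_i^{-mb}$, whose sum is at most $1$ and equals $1$ on $\{0<\tau\le\tau_0/2\}$. Call $Q_i$ \emph{good} if $\sigma(x_i)\ge\tau_i^{b-2}$. On the double of a good ball,
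\begin{equation}\label{eq:good}
|\nabla^2\hat v|+|\nabla^3\hat v|+K\le C\tau^{2-b},\qquad\operatorname{osc}\nabla^2\hat v\le C\tau^2 .
\end{equation}
By \eqref{eq:gauss}, the vectors $\nabla^2\hat v(x_i)(\xi,\xi)$ lie in a sector of angle $\pi/2$. Its unit bisector $H_i$ satisfies $H_i\cdot\nabla^2\hat v(x_i)(\xi,\xi)\ge\frac12|\nabla^2\hat v(x_i)(\xi,\xi)|$. Summing over good balls only, we set
\[
\chi=\sum\chi_i,\qquad h=\sum\tau_i^{a-1}\chi_iH_i,\qquad Y=(0,h,\nabla\hat v^\top h),\qquad\bar\rho^2=\tau^{a-1}\big(1+\chi|\nabla^2\hat v|\big).
\]
Then $|\nabla^mY|\le C\tau^{a-1-mb}$ for $m\le2$, and $\la\nabla\hat z,\nabla Y\ra=h\cdot\nabla^2\hat v$.

Consider the $C^1$ section $z=(\hat z+X+Y)\circ\Phi^{-1}$. In the rest of the proof, quantities that belong to $z$ are evaluated at $\Phi(x)$. The quadratic terms that contain $\nabla Y$ are $O(\tau^{a+1})$. So are the error caused by the oscillation in \eqref{eq:good} and, as $\tau\to0$, the effect of $\Phi$ on the defect. For small $\tau_0$ we obtain on $U$
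\begin{equation}\label{eq:defect}
c\big(\tau^a|\xi|^2+\tau^{a-1}dt(\xi)^2+\chi\tau^{a-1}|\nabla^2\hat v(\xi,\xi)|\big)\le D[z](\xi,\xi)\le C\bar\rho^2|\xi|^2 .
\end{equation}
Thus $z$ is a subsolution with slack set $U$. Moreover, $N=(\nabla z)\circ\Phi-\nabla\hat z$ satisfies, for small $\tau$ and $|x'-x|\le\tau^b$,
\begin{equation}\label{eq:N}
|N(x)|\le C\tau^{a-1-b},\qquad|N(x')-N(x)|\le C\tau^{a-1-2b}K(x)|x'-x| .
\end{equation}

\step{3 -- The size of the cells}
We claim that for small $\tau$
\begin{equation}\label{eq:r}
r_z\ge c\,\tau^{a-1}\max\{\chi,\tau/K\}.
\end{equation}
It suffices to check \eqref{eq:cell} with $x$ at the center of the ellipsoid and with $\theta/C$ in place of $\theta$. We may ignore $\Phi$ in the description of the ellipsoid, because $\nabla\Phi-I=O(\tau^{a-1})$ is small in the norm $|\cdot|_x$ by \eqref{eq:defect}.

Consider first $\hat z$ in place of $z$, with the norm $|\cdot|_x$ of $z$. If $|x'-x|_x\le c\tau^a/K$, then $K|x'-x|\le Cc\,\tau^{a/2}$. Both inequalities then follow from the definition of $K$ and \eqref{eq:defect}. Now let $\chi(x)>0$ and $|x'-x|_x\le c\chi\tau^{a-1}$. Then $|x'-x|\le C\tau^{a/2-1}$, so the segment $[x,x']$ lies in the double of a good ball. On this segment, \eqref{eq:gauss}, \eqref{eq:good} and \eqref{eq:defect} give
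\[
|\nabla^2\hat v(\xi,\eta)|\le C\big(\chi(x)\tau^{a-1}\big)^{-1}|\xi|_x|\eta|_x .
\]
Both inequalities follow by integration and \eqref{eq:int}.

By \eqref{eq:N}, passing from $\hat z$ to $z$ changes the left-hand sides of \eqref{eq:cell}, for unit vectors, by at most $C\tau^{a-1-2b}K|x'-x|$. In both cases this is $O(\tau^{a+1})$, which is negligible by \eqref{eq:defect}. This proves \eqref{eq:r}.

\step{4 -- Tameness}
If $\tau$ is small and $\chi(x)<1$, then $x$ lies in a ball that is not good. Since $\sigma$ is $1$-Lipschitz, $1/\tau\le C\sigma^{-1/(b-2)}$ there. Using \eqref{eq:r} and $\chi|\nabla^2\hat v|\le C\chi K$, we get
\begin{equation}\label{eq:ell}
\bar\rho^2/r_z\le C\big(K+\min\{1/\chi,K/\tau\}\big)\le C\bar K,\qquad\text{and hence}\qquad\bar\rho\le C\bar K\ell .
\end{equation}
Next, $\bar\rho(x')\le C(\bar\rho(x)+|x'-x|)$. If $|x'-x|\ge\tau(x')^{2b}$, this follows from $\bar\rho^2\le C\tau^{a-1-b}$. Otherwise it follows because $\chi|\nabla^2\hat v|$ has local Lipschitz constant $C\tau^{-2b}$. Finally, \eqref{eq:X} and Step~2 give $\Delta(\nabla\hat z+N,\nabla\hat z)\le C\bar\rho$ near $\partial U$. Together with \eqref{eq:Delta} and \eqref{eq:ell}, these estimates show that $K_z\le C\bar K$ near $\partial U$, on both sides.

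Where $\tau$ is bounded from below, we have $D[z]\ge c$, and the gradient of $z$ varies by at most $CK(x)|x'-x|$. Hence $\ell\ge c/K$ and $K_z\le CK$ there. Altogether $K_z\in L^p_{\rm loc}$. We also have $\sigma_z\ge c\tau^a/\bar K$ in $U$ and $\sigma_z\ge c\min\{\sigma,|t|\}$ in $B_3\setminus U$. A small negative power of $\sigma_z$ is therefore locally integrable.\qed

\subsection{The planar case: proof of Proposition~\ref{P:plane}}\label{S:plane}
\subsubsection{Atlases and spirals}
An \emph{atlas} on an open set $U\subseteq\R^d$ is a family of gauges $(\gamma_x)_{x\in U}$ with two properties. Acting on the first variable, $\gamma_x$ maps $0$ to $x$ and $B_1$ into $U$. Moreover, $\gamma_x^{-1}\gamma_{x'}$ stays in a fixed compact set for $x'\in\gamma_x(B_{1/4})$.

In the chart $\gamma_x$, a section $z$ is read as $\gamma_x^{-1}z$. Symmetric tensors are transformed like $D$, and amplitudes like increments of $v$. We write $\|\cdot\|_m$ for the supremum over all charts of the $C^m(B_{1/4})$-norm.

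As for any slowly varying metric \cite[Section~1.4]{Hormander}, there are partitions of unity $\sum\chi_i^2=1$ with bounded norms of all orders. Their supports can be taken in chart balls of any fixed small radius, and they split into boundedly many classes of pairwise disjoint sets. Let $S_\delta f=\sum\chi_i^2\,(f*\varphi^i_\delta)$. The convolution is taken in the $i$-th chart, with a kernel that reproduces polynomials of degree $80$. Since gauges are affine, $S_\delta$ maps sections to sections and satisfies the usual mollification estimates in the norms $\|\cdot\|_m$.

A \emph{scale} for a subsolution $z$ is a continuous function $0<r\le r_z$ on $U_z$ such that $\frac12\le r(x')/r(x)\le2$ whenever $|x'-x|_x\le r(x)/4$. Subsets of cells are cells, so $r_z$ itself is a scale. A scale defines an atlas. We let $\gamma_x$ be the gauge with factor $r(x)$ that maps $0$ to $z(x)$ and the section $(\xi,0,\xi/2)$ to the tangent plane of $z$, and whose matrix $A$ is upper triangular with positive diagonal. In this chart, \eqref{eq:cell} gives $|\nabla v|\le\theta$ and $|\nabla w-I/2|\le\theta$ on $B_1$. On passing from the chart to the original coordinates,
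\begin{equation}\label{eq:transfer}
\begin{gathered}
\text{$\Delta$ is multiplied by at most $\rho$, distances by at least $r/\rho$,}\\
\text{and $|\nabla^mv|$, for $m\ge2$, by at most $\rho^mr^{1-m}$.}
\end{gathered}
\end{equation}
If $z$ is defined on $\R^d$, then $\rho\to0$ at $\partial U_z$. Hence any $C^1$ section $z'$ on $U_z$ with $\|z'\|_1<\infty$, extended by $z$, is of class $C^1$ on $\R^d$.

Adding $(0,h,\nabla v^\top h)$ to a smooth section, where $h=\lambda^{-1}\beta\,(\cos\lambda\phi,\sin\lambda\phi)$ is a Nash spiral, changes the defect by
\begin{equation}\label{eq:spiral}
-\beta^2d\phi^2+2h\cdot\nabla^2v-\lambda^{-2}d\beta^2 .
\end{equation}

\begin{lemma}[Prescribing the defect approximately]\label{L:nash}
Let $z$ be a subsolution with a scale. There is a tensor $G$ on $U_z$, with $|G-I|\le\frac12$ in all charts and $\|G\|_m\le C(d,m)$, such that the following holds. Let $\eta>0$, and let $0\le T\le G/2$ be a tensor with finite norms of all orders. Then there is a smooth section $z'$ on $U_z$ with
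\[
\|D[z']-T\|_0\le\eta,\qquad\|z'\|_1\le C(d).
\]
Its higher norms are bounded in terms of $d$, $\eta$ and the norms of $T$.
\end{lemma}
\begin{proof}
For small $\delta=\delta(d)$, the gradient of $S_\delta z$ is within $C(\theta+\delta)$ of that of $z$ in all charts. Put $G=D[S_\delta z]$. On a compact set of positive definite matrices, every matrix is a sum of fixed rank-one squares, with coefficients that are squares of smooth functions of the matrix \cite{Nash}. With a partition of unity we get $G-T=\sum\beta_i^2d\phi_i^2$, where the $\phi_i$ are affine and the terms form $C(d)$ classes with disjoint supports. We add the corresponding spirals class by class, with rapidly increasing frequencies, and use \eqref{eq:spiral}.
\end{proof}

\subsubsection{Exact correction on a curved surface}
\begin{lemma}\label{L:correct}
Let $d=2$ and $C_0\ge1$. Consider an atlas and a tensor $G$ with $\|G\|_{70}\le C_0$ and $G\ge I/2$ in all charts. Let $\delta>0$ be small, depending only on $C_0$ and on the compact set of the atlas. Suppose that a smooth section $z$ satisfies
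\[
\|z\|_{72}\le C_0,\qquad|\nabla^2v|\ge1/C_0\ \text{ in all charts},\qquad\|D[z]-\delta G\|_{70}\le\delta^2 .
\]
Then there is a $C^3$ solution $z'$ with $\|z'-z\|_3\le1$.
\end{lemma}
\begin{proof}
\step{1 -- Choice of phases}
Call a phase $\phi$ \emph{admissible} on a set if $|\nabla^2v(d\phi^\perp,d\phi^\perp)|\ge c$ there. A nonzero quadratic form vanishes on at most two lines. On each patch of a sufficiently fine partition of unity we can thus rotate a $G$-equilateral triple of covectors so that all three are admissible. After relabeling we have affine phases $\phi_i$, cut-off functions $\chi_i$ and linear functionals $\pi_i$ with
\[
T=\sum\chi_i^2\,\pi_i(T)\,d\phi_i^2\quad\text{for all }T,\qquad\pi_i(G)\ge c\quad\text{on }\operatorname{supp}\chi_i .
\]
Split the indices into boundedly many classes with disjoint supports, and multiply the phases of successive classes by rapidly increasing constants, adjusting the $\pi_i$. Then, for $i\ne j$, the phases $\phi_i\pm\phi_j$ are admissible on the common support as well.

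\step{2 -- The inductive hypothesis}
Let $z_0=z$, $\lambda_0=\delta^{-1/8}$ and $\lambda_{k+1}=\lambda_k^{5/4}$. With $\lambda=\lambda_k$ and $\mu=\lambda^{4/5}$, we maintain for $0\le m\le70$
\[
\|z_k-z\|_3\le\sum_{i<k}\lambda_i^{-1},\qquad\|z_k\|_{m+2}\le2C_0\mu^m,\qquad\|D[z_k]-\lambda^{-8}G\|_m\le\lambda^{-8}\mu^{m-1/2}.
\]
This holds for $k=0$. It suffices to construct $z_{k+1}$ with
\begin{equation}\label{eq:stage}
\|z_{k+1}-z_k\|_m\le C\lambda^{m-5}\quad(m\le72),\qquad\|D[z_{k+1}]-\lambda^{-10}G\|_m\le C\lambda^{m-11}\quad(m\le70),
\end{equation}
where $C$ does not depend on $k$ or $\delta$. For small $\delta$ the hypothesis then propagates, and $z_k$ converges in $\|\cdot\|_3$ to a solution.

Let $\bar z$ and $\bar D$ arise from $z_k$ and $D[z_k]-\lambda^{-10}G$ by smoothing at length $\lambda^{-9/10}$. For $m\le70$,
\begin{equation}\label{eq:moll}
\|\nabla(v_k-\bar v)\|_m+\lambda^8\|D[z_k]-\lambda^{-10}G-\bar D\|_m\le C\lambda^{m-7}.
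\end{equation}
Write $f=\mathcal O(s)$ if $\|f\|_m\le C_ms\lambda^{9m/10}$ for all $m$. Then $\nabla^2\bar v$ and $\lambda^8\bar D$ are $\mathcal O(1)$, and they are uniformly close to $\nabla^2v$ and $G$, respectively. We set $z_{k+1}=z_k+(0,h,\nabla\bar v^\top h+\omega)$, so that
\begin{equation}\label{eq:newdefect}
D[z_{k+1}]=D[z_k]+L(h,\omega)-\nabla h^\top\nabla h-2\sym\big(\nabla(v_k-\bar v)^\top\nabla h\big),
\end{equation}
where $L(h,\omega)=2\sym\nabla\omega+2h\cdot\nabla^2\bar v$.

\step{3 -- Approximate inversion of $L$}
For an admissible phase $\phi$ and complex amplitudes $H,W$ we have
\begin{gather*}
L\big((H,\lambda^{-1}W)e^{\mathrm i\lambda\phi}\big)=\big(\Sigma(H,W)+2\lambda^{-1}\sym\nabla W\big)e^{\mathrm i\lambda\phi},\\
\Sigma(H,W)=2\mathrm i\sym(d\phi\otimes W)+2H\cdot\nabla^2\bar v .
\end{gather*}
By admissibility, the pointwise map $\Sigma$ has a right inverse that is $\mathcal O(1)$. Its kernel contains an element whose $H$-component is a real unit vector $\nu\perp\nabla^2\bar v(d\phi^\perp,d\phi^\perp)$. We correct the term $2\lambda^{-1}\sym\nabla W$ sixty times with the right inverse, gaining a factor $\lambda^{-1/10}$ each time. This yields two linear constructions that do not enlarge supports:
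\begin{enumerate}[(i)]
\item For $F=\mathcal O(s)$ there is $(H,W)=\mathcal O(s)$ for which the bracket above equals $F+\mathcal O(s\lambda^{-6})$.
\item For a real function $\beta=\mathcal O(s)$ there is $(H,W)=\mathcal O(s)$ with $H=\sqrt2\,\beta\nu+\mathcal O(s\lambda^{-1/10})$, for which the bracket is $\mathcal O(s\lambda^{-6})$.
\end{enumerate}

\step{4 -- The perturbation}
Let $T=\mathcal O(1)$ be uniformly close to $G$. Apply (ii) to $\beta_i=\chi_i\pi_i(T)^{1/2}$ and set
\[
(h_1,\omega_1)=\lambda^{-5}\operatorname{Re}\sum(H_i,\lambda^{-1}W_i)e^{\mathrm i\lambda\phi_i}.
\]
Then
\[
\nabla h_1^\top\nabla h_1=\lambda^{-8}\Big(T+R(T)+\operatorname{Re}\sum_\phi F_\phi e^{\mathrm i\lambda\phi}\Big).
\]
Here $\phi$ runs through the admissible phases $2\phi_i$ and $\phi_i\pm\phi_j$, and $F_\phi=\mathcal O(1)$. The non-oscillating remainder satisfies $R(T)=\mathcal O(\lambda^{-1/10})$, and $R(T)-R(T')=\mathcal O(s\lambda^{-1/10})$ whenever $T-T'=\mathcal O(s)$. Thirty iterations of $T\mapsto\lambda^8\bar D-R(T)$, starting at $\lambda^8\bar D$, produce a tensor $T$ with $T+R(T)=\lambda^8\bar D+\mathcal O(\lambda^{-3})$.

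For this $T$, construction (i) gives waves $(h_2,\omega_2)$ of amplitude $\mathcal O(\lambda^{-8})$ whose image under $L$ cancels the oscillating sum up to $\mathcal O(\lambda^{-14})$. Take $(h,\omega)=(h_1+h_2,\omega_1+\omega_2)$. Since $\nabla h_1$ and $\nabla h_2$ have sizes $\lambda^{-4}$ and $\lambda^{-7}$, the estimates \eqref{eq:stage} follow from \eqref{eq:moll} and \eqref{eq:newdefect}.
\end{proof}

\subsubsection{Proof of Proposition~\ref{P:plane}}
Let $z$ be the subsolution of Section~\ref{S:core}. Now $\hat z$ is smooth, so $\chi=1$ near $\partial U$. The difference $\Gamma^\e-\Gamma$ is supported within distance $C\e$ of finitely many rays and is constant along them. Hence $x\cdot\nabla t\le-|x|+|x|^2/5+C\e<0$ on $B_3\setminus B_{2s}$, provided $\e$ was chosen small. Thus $U$ is a smooth star-shaped disc.

\step{1 -- A global phase}
By a $C^1$-small modification we make $z$ affine near $0$. In a suitable gauge it then equals $(\xi,0,\xi/2)$ on $B_1$. We replace $\xi/2$ by $g(|\xi|)\xi/2$, where $g$ is smooth and nondecreasing, $g(s)=s^2$ near $0$, and $g=1$ near $1$. The new subsolution, still called $z$, has slack set $U'=U\setminus\{0\}$. Near $0$ its defect is comparable to $|x|^2I$.

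By \eqref{eq:r}, $z$ has a smooth scale $r$ that equals $c|x|^2$ near $0$ and $c\tau^{a-1}$ near $\partial U$. By \eqref{eq:defect}, $\rho^2/r$ is bounded. Choose a smooth function $\phi$ on $U'$ with positive radial derivative that equals $\log|x|$ near $0$ and $\tau^{(3-a)/2}$ near $\partial U$.

In the charts, $|d\phi|\ge c$, and all derivatives of $\phi$ of positive order are bounded. Near $0$ this follows by scaling. Near $\partial U$, \eqref{eq:defect} shows that $dt$ has size comparable to $\tau^{(a-1)/2}$ in the charts, and that the chart domains have diameter at most $C\tau^{a/2-1}$. Thus $d\phi$ has size comparable to $1$, and the derivatives of order $m\ge2$ are at most $C\tau^{(3-a)/2+m(a/2-2)}\le C$. Likewise, the amplitude $\beta=c_1r$ has finite norms of all orders. We fix $c_1>0$ such that $\beta^2d\phi^2\le G/4$, with $G$ from Lemma~\ref{L:nash}.

\step{2 -- Removal of the defect}
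For small $\delta$, apply Lemma~\ref{L:nash} with $T=\beta^2d\phi^2+\delta G$ and $\eta=\delta^2/2$. Then add one more spiral, with amplitude $\beta$, phase $\phi$ and frequency $\lambda$. Call the result $z''$. We pass to a new atlas by centering each chart on $z''$ and composing it with the homothety of ratio $1/\lambda$.

As $\lambda\to\infty$, in the new charts $z''$ approaches, with all derivatives, an affine section of bounded gradient plus a spiral with constant amplitude and affine phase. For such a spiral $|\nabla^2v|=\beta|d\phi|^2\ge c$. For $\lambda\ge\lambda(\delta)$, the first two hypotheses of Lemma~\ref{L:correct} therefore hold with a constant $C_0$ and a compact set that do not depend on $\delta$. The third follows from \eqref{eq:spiral}.

We fix $\delta$ and then $\lambda$. This gives a solution on $U'$ with finite norm $\|\cdot\|_3$ in the original atlas. Extended by $z$, it is a $C^1$ solution on $\R^2$. By \eqref{eq:transfer}, $|\nabla^2v|\le C\rho^2/r\le C$ in $U'$, and $|\nabla^3v|$ is bounded by a negative power of $\dist(\cdot,\partial U')$. Outside $U$ the solution equals the smooth section $\Gamma^\e$. It is thus of class $C^{1,1}$ and $p$-tame.\qed

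\subsection{Refolding: proof of Proposition~\ref{P:fill} and Theorem~\ref{T2}}\label{S:fill}
\begin{lemma}[Refolding with finitely many models]\label{L:refold}
Let $d\ge3$ and $1\le p<3$, and assume Theorem~\ref{T2} for cones of order less than $d$. Then there are $c_0,\e_0>0$, a compact set $\mathcal G$ of gauges and finitely many $p$-tame resolutions, called models, with the following property. Let $z$ be any subsolution with a scale, and let $0<\e<\e_0$. Then there is a subsolution $z^+$ on $U_z$ that, in each chart, coincides on $B_{c_0}$ with $\gamma\widetilde\Gamma^\e$ for some $\gamma\in\mathcal G$ and some model $\widetilde\Gamma$.
\end{lemma}
\begin{proof}
All constants and all finite lists in this proof depend only on $d$ and $p$. By $\dist$ we denote the length distance of the metric $D/r^2$ on $U_z$. On balls of radius $1/20$ it is comparable to the Euclidean distance in a chart.

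\step{1 -- Rational gauges}
The gauges whose matrix $A$ is upper triangular with positive diagonal form a group $\mathsf{AN}$. Here $\mathsf A$ consists of the diagonal scalings. The normal subgroup $\mathsf N$ is generated by the translations, the shears, and the scalings with $r=1$ and unipotent $A$. Acting on $(1,x,v,w)$, the group $\mathsf N$ is a unipotent matrix group defined over $\Q$. Its integer points $\mathsf N_\Z$ therefore form a cocompact subgroup \cite[Chapter~II]{Rag}.

Let $\mathcal R$ be the set of products $\mathsf a\mathsf n$, where $\mathsf n\in\mathsf N_\Z$ and the diagonal entries of $\mathsf a\in\mathsf A$ are powers of $2$. Every element of $\mathsf{AN}$ is an element of $\mathcal R$ times an element of a fixed compact set. A compact subset of $\mathsf{AN}$ contains only finitely many quotients $\mathsf n^{-1}\mathsf a^{-1}\mathsf a'\mathsf n'$ of elements of $\mathcal R$. Indeed, $\mathsf a^{-1}\mathsf a'$ then takes finitely many values, so the quotients have bounded entries and bounded denominators.

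\step{2 -- A generic net}
Let $C_1$ be large, then $\delta$ small, and put $R=3C_1\delta$, so that $3R<1/20$. Take a maximal $\delta$-separated set $(x_i)$ in $U_z$. Choose $g_i\in\mathcal R$ with $\gamma_{x_i}^{-1}g_i$ in a fixed compact set. By Step~1, for each $s$ the gauges $g_i^{-1}g_j$ with $\dist(x_i,x_j)\le s$ belong to a finite list.

Distribute the indices into $m_0$ rounds so that points of the same round have distance greater than $R$. Also give them finitely many colors so that points of the same color have distance greater than $2m_0R$. The points $g_i^{-1}z(x_i)$ lie in a fixed bounded set, which we cover by cubes of side $\delta^2$. For each pair of a color and a cube, fix a point in that cube, in such a way that all coordinates of all these points are algebraically independent over $\Q$. Let $z_i$ be the image under $g_i$ of the point assigned to the color of $i$ and to a cube containing $g_i^{-1}z(x_i)$.

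Then $z_i$ is $C\delta^2$-close to $z(x_i)$ in the chart at $x_i$. The points $z_j$ with $\dist(x_i,x_j)\le m_0R$ have algebraically independent coordinates. In a chart we have $q(z(x)-z(x'))\ge\frac12|x-x'|^2$. Hence $q(z_i-z_j)>0$ if $0<\dist(x_i,x_j)\le1/20$.

Let $\zeta\in E$ lie over $x\in U_z$, and suppose that $q(\zeta-z_j)\ge0$ whenever $\dist(x,x_j)\le C_1\delta$. In the chart at $x$ write $\zeta=(0,v,w)$. There is such a point $z_j=(\xi,v_j,w_j)$ with $|z_j|\le C\delta$ and $\xi\cdot w\ge\delta|w|$. Then
\[
0\le q(\zeta-z_j)\le-2\delta|w|+C\delta^2-|v-v_j|^2 ,
\]
so that $|\zeta|\le C\delta$, with $C$ independent of $C_1$. We call a point \emph{pinned} if it satisfies this last bound. The points $z_j$ are pinned. For large $C_1$,
\begin{equation}\label{eq:pinned}
q(\zeta-\zeta')>0\quad\text{if $\zeta,\zeta'$ are pinned and their distance lies in $[C_1\delta,1/20]$.}
\end{equation}

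\step{3 -- No vertical directions}
Let $i$ belong to round $m$, and consider the points $z_j$ with $\dist(x_i,x_j)\le mR$. They span $E$ affinely. Let $\mathbb K_i$ be the field of real numbers that are algebraic over the field generated by the numbers $q(z_j-z_k)$. Let $\mathcal A_i$ be the set of affine combinations of these points with coefficients in $\mathbb K_i$. Diagonalizing $q$ over $\mathbb K_i$, we find coordinates $(y,u)$ in which $q=|y|^2-|u|^2$ and $\mathcal A_i$ is the set of points with coordinates in $\mathbb K_i$.

We claim that no null $d$-plane $\Pi$ spanned by points of $\mathcal A_i$ contains a vertical direction. Suppose that one does. The coefficients of the spanning points are values of $\Q$-semialgebraic functions at the numbers $q(z_j-z_k)$. Consider all configurations $(z_j')$ for which the same functions produce a null $d$-plane with a vertical direction. By the Tarski--Seidenberg theorem they form a $\Q$-semialgebraic set. It contains $(z_j)$, which satisfies no nontrivial rational polynomial equation, and so it contains a neighborhood of $(z_j)$. A rotation $Q$ as in Lemma~\ref{L:brehm}(c) preserves the numbers $q(z_j-z_k)$. Hence $Q\Pi$ contains a vertical direction for all $Q$ near the identity. This contradicts that lemma.

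\step{4 -- Construction of a fold}
Round by round, we construct congruent graphs $\mathcal M_i$ and sets $S_i\subseteq\mathcal M_i$. Each $S_i$ is a finite union of null simplices with corners in $\mathcal A_i$. Its projection contains the ball of radius $2\delta$ about $x_i$ and lies in the ball of radius $C_1\delta/2$. The graph $\mathcal M_i$ contains all $z_j$, and all $S_j$ from earlier rounds, with $\dist(x_i,x_j)\le R$. In particular, $S_i$ is pinned.

Let $F_i\subseteq\mathcal A_i$ consist of these $z_j$ and of the corners of these $S_j$. We check that $F_i$ is monotone. Pairs at distance at least $C_1\delta$ are covered by \eqref{eq:pinned}, and pairs of net points by Step~2. Any other pair involves two indices at distance at most $R$. It therefore lies in one graph $\mathcal M_j$ that has already been constructed.

Lemma~\ref{L:brehm}(a) gives $\mathcal M_i\supseteq F_i$ with corners in $\mathcal A_i$. By Lemma~\ref{L:brehm}(b) and Step~3, it contains the sets $S_j$ above and is a fold over an open set. Its part over the closed ball of radius $C_1\delta/2$ about $x_i$ is pinned, hence compact, and it contains $z_i$. By connectedness the fold covers this ball. We obtain $S_i$ from a fine subdivision of $\mathcal M_i$, keeping the simplices that meet a ball of radius $C\delta$ about $z_i$ in the chart $g_i$.

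The sets $S_i$ agree on overlaps and define a fold $f$ over $U_z$. By induction over the rounds, the data of the $i$-th construction, read in the chart $g_i$, belong to a finite list. These data are $z_i$, $F_i$ and the points that define $\mathcal A_i$. We fix one outcome for each item of the list. Then the sets $g_i^{-1}S_i$ belong to a finite list as well.

\step{5 -- Resolution of the fold}
If $f_x=f_{x'}$, then $q(f(x)-f(x'))=0$. By \eqref{eq:pinned}, $\dist(x,x')$ is less than $C_1\delta$ or greater than $1/20$. In the second case we treat the two cones as different. We attach each tangent cone to a nearby $x_i$ and read it in the chart $g_i$.

We now resolve the cones by increasing order, with exponents that decrease to $p$. We use Theorem~\ref{T2} for orders less than $d$, and Proposition~\ref{P:core} for order $d$. At each stage, a cone together with the resolutions of its tangent cones belongs to a finite list, and we fix one outcome for each item. These outcomes are the models. Finally we glue them by Lemma~\ref{L:glue}. Only finitely many local configurations occur, so $\e_0$ and $c_0$ can be chosen uniformly.
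\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:fill}, assuming Theorem~\ref{T2} for orders less than $d$]
\step{1 -- One generation}
Let $z$ be any subsolution on $\R^d$, with the scale $r_z$. Lemma~\ref{L:nash} with $T=4\eta G$ gives a section $z'$ on $U_z$ with $\eta D[z]\le D[z']\le7\eta D[z]$ and $\|z'\|_2\le C(d,\eta)$. Thus $c(d,\eta)\,r_z$ is a scale for $z'$. Let $z^+$ be obtained from $z'$ by Lemma~\ref{L:refold}.

The gradients of the rescaled models are bounded independently of $\e$. Hence $D[z^+]\le CD[z']$, with $C$ independent of $\eta$ and $\e$. We fix $\eta$ so small that the first of the following estimates holds. The second then follows from \eqref{eq:transfer}:
\begin{equation}\label{eq:amp}
\rho^+\le\rho/(2C_\Delta),\qquad\Delta(\nabla z^+,\nabla z)\le C\rho .
\end{equation}
Extended by $z$, the section $z^+$ is a subsolution on $\R^d$. After changing $c_0$ and $\mathcal G$, the description in Lemma~\ref{L:refold} holds in the charts of $z$.

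Choose $\alpha\in(0,1]$ admissible in the definition of tameness for all models and for the subsolution given in the proposition. Define the cost
\[
J(z)=\int_{U_z}\big(\kappa^p+\ell^{-\alpha}\big)\,dx .
\]
Each model has finite cost, and $J(\widetilde\Gamma^\e)\le\e^{d-p}J(\widetilde\Gamma)$ for $\e\le1$. Cover $U_z$, with bounded overlap, by the images of $B_{c_0/4}$ under charts. On each of these sets, $\kappa$ and $\ell$ are constant up to a bounded factor. For small $\e$, a component of $U_{z^+}$ that meets such a set is a component of the slack set of the corresponding model. By \eqref{eq:transfer} and summation,
\[
J(z^+)\le C\e^{d-p}J(z),
\]
with $C$ independent of $z$ and $\e$. Since $p<d$, we can fix $\e$ such that $J(z^+)\le J(z)/2$.

For $x\in U_z$, let $K^+(x)$ be the supremum in \eqref{eq:K} for $z^+$, taken over $0<|x'-x|\le c_1\ell(x)$, where $c_1=c_0/10$. The models are tame and $\e$ is now fixed. The same covering and \eqref{eq:transfer} therefore give
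\begin{equation}\label{eq:paid}
\int_{U_z}(K^+)^p\,dx+\int_{U_z\setminus U_{z^+}}\sigma_{z^+}^{-\alpha/2}\,dx\le CJ(z).
\end{equation}
For the second integral we used that $\sigma_{z^+}$ is at least $c\ell^2$ times its value in the chart. Here $c$ also depends on upper bounds for $\rho$ and $\operatorname{diam}U_z$, which do not increase from $z$ to $z^+$.

\step{2 -- Iteration}
Let $z_0$ be the given subsolution and $z_{i+1}=z_i^+$. Denote the associated quantities by $U_i,\rho_i,\ell_i$, and let $K_i^+$ be the function $K^+$ on $U_i$, extended by zero. We have $J(z_i)\le2^{-i}J(z_0)<\infty$, and in particular $|U_i|\to0$. By \eqref{eq:amp} and \eqref{eq:Delta}, the $z_i$ converge in $C^1$ to a solution $z_\infty$. It equals $z_i$ outside $U_i$ and satisfies
\begin{equation}\label{eq:tail}
\Delta(\nabla z_\infty,\nabla z_i)\le C\rho_i .
\end{equation}

Let $x\notin\bigcap_iU_i$ and $0<|x'-x|\le1$. Let $i$ be the first index with $|x'-x|>c_1\ell_i(x)$. By \eqref{eq:Delta} and \eqref{eq:tail},
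\[
\Delta\big(\nabla z_\infty(x),\nabla z_\infty(x')\big)\le C\Delta\big(\nabla z_i(x),\nabla z_i(x')\big).
\]
The right-hand side is at most $CK_{z_0}(x)|x'-x|$ if $i=0$, and at most $CK_{i-1}^+(x)|x'-x|$ otherwise. Thus, almost everywhere,
\[
K_{z_\infty}^p\le C\Big(K_{z_0}^p+\sum_i(K_i^+)^p\Big).
\]
This is locally integrable by \eqref{eq:paid}. Outside $U_i$ we have $\sigma_{z_\infty}\ge\sigma_{z_i}$. Hence \eqref{eq:paid} also shows that $\sigma_{z_\infty}^{-\alpha/2}$ is locally integrable, and $z_\infty$ is $p$-tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2} and conclusion]
We argue by induction on the order $j$. The case $j=0$ is trivial. After a gauge, the vertices of $\Gamma$ are the points $((0,\bar x),0,0)$ with $\bar x\in\R^{d-j}$. Then $\Gamma$, its tangent cones and their given resolutions have components $v,w$ that do not depend on $\bar x$. Since they are solutions, the last $d-j$ components of $w$ are constant. They vanish, because each of these sections agrees with $\Gamma$ somewhere. We may therefore assume $d=j$.

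For $j=1$, a gauge gives $v'=\operatorname{sign}(x)\,\nu$ and $w'=|\nu|^2/2$ for some $\nu\in\R^2$. Choose a smooth odd function $g$ that equals $1$ on $[1,\infty)$ and satisfies $\int_\R(g^2-1)\,dx=0$. Then $v'=g\nu$, $w'=g^2|\nu|^2/2$ defines a smooth solution that agrees with $\Gamma$ outside $[-1,1]$.

The case $j=2$ is Proposition~\ref{P:plane}. For $j\ge3$, the induction hypothesis and the preceding proof give Proposition~\ref{P:fill} in dimension $j$. We apply it to the subsolution of Proposition~\ref{P:core}. The modification takes place in a bounded set, so the result is a compatible resolution. This completes the induction and proves both Theorem~\ref{T2} and Proposition~\ref{P:fill}.
\end{proof}

\end{document}
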